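\documentclass[a4paper,12pt,twoside]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\def\Irr{{\rm Irr}}
\def\End{{\rm End}}
\def\Cl{{\rm Cl}}
\def\HP{{\rm HP}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\Spin{{\rm Spin}}
\def\sn{{\rm sn}}
\def\un{{\rm un}}
\def\red{{\rm red}}
\def\infch{{\rm inf.ch.}}
\def\q{{/\!/}}

\begin{document}
\title{Cocharacters, reducibility and the extended quotient for reductive $p$-adic groups}
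\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every Bernstein component of every reductive $p$-adic group we construct the cocharacters and the flat family conjectured by Aubert, Baum and Plymen, and a compatible bijection from an open subset of the extended quotient. On the way we prove Lusztig's conjecture that the Hecke algebra parameters are powers of $q$. The remaining assertions of the Aubert--Baum--Plymen conjecture are false, even for split groups.
\end{abstract}

\section{Introduction}

The conjecture of Aubert, Baum and Plymen \cite{ABP} models a Bernstein component on an extended quotient $D\q W$. It predicts that cocharacters, evaluated at $\sqrt q$, recover the infinitesimal character and the points of reducibility. They proved it for $\SL(2)$, for $\GL(n)$ and for one component of $G_2$.

Versions have since been proved for the principal series of split groups \cite{ABPS2} and for split classical groups \cite{Mo}; for tame groups see also \cite{Mi}. Inner forms of $\SL(n)$ require a twist by a $2$-cocycle \cite{ABPS3}, but no twist was expected for quasi-split groups \cite{ABPS1,So4}. The most general results are due to Solleveld. He treated affine Hecke algebras, with monomials in the parameters in place of cocharacters \cite{So2}. For arbitrary groups he found a bijection with a twisted extended quotient, which records the unitary part of the infinitesimal character \cite{So3}, and he computed the periodic cyclic homology \cite{So4}.

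Theorem \ref{main} below supplies the cocharacters, the whole infinitesimal character and the variety of reducibility, with no hypothesis on the group or the field. Such cocharacters can exist only if the reducibility points of rank one are powers of $\sqrt q$. So we first prove that Hecke algebra parameters are powers of $q$ (Theorem \ref{par}), as conjectured by Lusztig \cite{Lu}. This was known for most types of simple groups \cite{So5}, and for tame groups when $p$ does not divide the order of the Weyl group \cite{AFMO,Oh}. Our proof is uniform.

The rest of the conjecture fails. The bijection cannot always be continuous (Theorem \ref{cont}). For the split group $\Spin(11)$ the twist cannot be omitted, either from the bijection or from the homology (Theorem \ref{spin}).

\section{The extended quotient and its regular locus}

Suppose that a finite group $\Gamma$ acts on a complex affine variety $X$. We write
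\[X\q\Gamma=\{(\gamma,x):\gamma x=x\}/\Gamma\]
for the extended quotient, $[\gamma,x]$ for its points and $\pi\colon X\q\Gamma\to X/\Gamma$ for the projection. The points $[1,x]$ form an open and closed copy of $X/\Gamma$. The image of its complement under $\pi$ is the reduced quotient $(X/\Gamma)_\rho$.

Let $\natural$ be a $2$-cocycle of $\Gamma$ with values in $\C^\times$. For commuting $\gamma,\gamma'$ put $\kappa(\gamma,\gamma')=\natural(\gamma,\gamma')/\natural(\gamma',\gamma)$. This root of unity depends only on the class of $\natural$.

\begin{defn}
An element $\gamma$ of a subgroup $J\subset\Gamma$ is \emph{regular in $J$} if $\kappa(\gamma,\gamma')=1$ for all $\gamma'\in J$ commuting with $\gamma$. The \emph{regular locus} $(X\q\Gamma)_\natural$ consists of the $[\gamma,x]$ with $\gamma$ regular in the isotropy group $\Gamma_x$.
\end{defn}

The traces on the twisted group algebra $\C[J,\natural]$ have a basis with one member supported on each regular class. So the regular locus is a geometric model of the twisted extended quotient. If $\natural$ is trivial it is all of $X\q\Gamma$.

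\begin{lem}
The regular locus is Zariski open and contains $X/\Gamma$.
\end{lem}
\begin{proof}
Its complement is the image, under a finite morphism, of the union of the closed sets $\{\gamma\}\times(X^\gamma\cap X^{\gamma'})$ with $\kappa(\gamma,\gamma')\ne1$.
\end{proof}

\section{Bernstein components of $p$-adic groups}

Let $F$ be a nonarchimedean local field, of any characteristic, whose residue field has characteristic $p$ and $q$ elements. Let $G$ be a connected reductive group over $F$, which we identify with its $F$-points. Fix an inertial class $\fs=[M,\sigma]_G$. Let $D$ be the orbit of $\sigma$ under the group $\Psi(M)$ of unramified characters, and $W$ the stabilizer of $D$ in $N_G(M)/M$. For $x\in D$, let $I(x)$ be the normalized induced representation. The points where it is reducible form $(D/W)_\red$.

The variety $D$ is a torsor under a torus $T$, a finite quotient of $\Psi(M)$. Put $\fa=X_*(T)\otimes\R$. For $v=\sum c_ih_i\in\fa$ with $h_i\in X_*(T)$, write $v\cdot x=\prod h_i(q^{c_i/2})\,x$. If $D_\un$ is the set of unitary points, $(v,u)\mapsto v\cdot u$ is a $W$-equivariant bijection $\fa\times D_\un\to D$. We recall two known results.

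\medskip
\noindent\textbf{(P1)} (Harish-Chandra, Silberger, Heiermann; see \cite[\S1]{So5}.) Let $M_\alpha$ be a Levi subgroup in which $M$ is maximal. The composite of the two standard intertwining operators in $M_\alpha$ is a rational function $j_\alpha$ on $D$. Discard those $M_\alpha$ for which it is constant. For the others,
\begin{equation}\label{j}
j_\alpha=c\,\frac{(Z-a)(Z+b)}{Z^2-4},\quad Z=X_\alpha+X_\alpha^{-1},\quad a=q_\alpha+q_\alpha^{-1},\quad b=q_{\alpha*}+q_{\alpha*}^{-1},
\end{equation}
with real numbers $c>0$, $q_\alpha>1$ and $1\le q_{\alpha*}\le q_\alpha$. Here $|X_\alpha|=1$ on $D_\un$ and $X_\alpha(\psi x)=\alpha(\psi)X_\alpha(x)$, where $\alpha$ generates the character group of $T/\Psi(M_\alpha)$. The characters $\pm\alpha$ form a root system, with coroots $\pm\alpha^\vee\in X_*(T)$. The reflection $s_\alpha\in W$ fixes every pole of $j_\alpha$. If $|X_\alpha(x)|\ne1$, the representation of $M_\alpha$ induced from $x$ is reducible exactly when $j_\alpha(x)=0$.

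\medskip
For $u\in D_\un$ let $R_u$ be the root system of those $\alpha$ for which $u$ is a pole of $j_\alpha$. For $\alpha\in R_u$ put $k_\alpha=2\log_qq_\alpha$ if $X_\alpha(u)=1$, and $k_\alpha=2\log_qq_{\alpha*}$ if $X_\alpha(u)=-1$. We have $W_u=W(R_u)\rtimes\Gamma_u$, where $\Gamma_u$ is the stabilizer of a base.

\medskip
\noindent\textbf{(P2)} \cite[Theorems A, B, C]{So3}. The action of $W$ on $D$ lifts to the action of a finite group $\hat W$ on $\hat D=\Psi(M)$, with the same isotropy groups, so that $\hat D\q\hat W=D\q W$. Intertwining operators define a $2$-cocycle $\natural$ of $\hat W$, whose class on $W_u$ is inflated from a cocycle $\natural_u$ of $\Gamma_u$. The representations of finite length with cuspidal support in $W(\fa\cdot u)$ form a category equivalent to that of the finite-dimensional modules, with weights in $\fa$, over the twisted graded Hecke algebra
\[\HH_u=\HH(R_u,k)\rtimes\C[\Gamma_u,\natural_u].\]
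The equivalence respects temperedness and parabolic induction. In particular it matches the infinitesimal character $W(v\cdot u)$ with the central character $W_uv$. (Passing from right to left modules inverts $\natural_u$, which does not affect regularity.)

\begin{thm}\label{main}
Let $G$ and $\fs$ be arbitrary. To each $w\in W$ and each connected component $Y$ of $D^w$ one can attach a cocharacter $h_{w,Y}\colon\C^\times\to T$, trivial for $w=1$, with the following properties.

(1) The formula $\pi_t[w,x]=W\,h_{w,Y}(t)x$, for $x\in Y$, defines an algebraic family of finite morphisms $\pi_t\colon D\q W\to D/W$, $t\in\C^\times$, with $\pi_1=\pi$.

(2) There is a bijection
\[\mu\colon(D\q W)_\natural\to\Irr(G)^\fs\quad\text{with}\quad(\infch)\circ\mu=\pi_{\sqrt q},\]
and $\mu[w,x]$ is tempered if and only if $x$ is unitary.

(3) The varieties $\fX_t=\pi_t(D\q W-D/W)$ underlie the fibres of a flat family over $\C^\times$, and
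\[\fX_1=(D/W)_\rho,\qquad\fX_{\sqrt q}=(D/W)_\red.\]
\end{thm}

Parts (1) and (3) concern the whole extended quotient, whatever $\natural$ may be. The fibres in (3) need not be reduced, as happens already for $\SL(2)$ in \cite{ABP}. We do not claim that $\mu$ is canonical.

\begin{thm}\label{par}
For all $G$, $\fs$ and $\alpha$, the numbers $q_0=q_\alpha/q_{\alpha*}$ and $q_1=q_\alpha q_{\alpha*}$ are integral powers of $q$.
\end{thm}

This gives part (i) of Lusztig's conjecture as formulated in \cite{So5}. We do not address part (ii), the comparison with unipotent blocks.

\section{Maximal Levi subgroups}

In proving Theorem \ref{par} we may assume $G=M_\alpha$. Write $j$, $X$, $s$ for $j_\alpha$, $X_\alpha$, $s_\alpha$. Let $P=MU$ and $\bar P=M\bar U$ be the two parabolic subgroups with Levi factor $M$, and let $A_M\supset A_G$ be the maximal split central tori. We show in turn that $q_i$ is rational, that it is a power of $p$, and that $q-1$ divides $(q_i-1)^2$.

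The first step adapts Zalesskii's proof that idempotents in a group ring have rational trace \cite{Za}. Let $K$ be a compact open subgroup, of volume $1$.

\begin{lem}\label{zal}
Let $A\subset\C$ be a finitely generated ring.

(a) For almost all primes $\ell$, every compactly supported $K$-biinvariant function $f\colon G\to A$ satisfies $f^{*\ell}(1)\equiv f(1)^\ell \bmod\ell A$.

(b) If $y\in A$ and $y^\ell\equiv y\bmod \ell A$ for almost all $\ell$, then $y\in\Q$.
\end{lem}
\begin{proof}
(a) Embedding $G$ in some $\GL(N,F)$ shows that almost all $\ell$ are prime to the pro-order of every compact subgroup. We have
\[f^{*\ell}(1)=\sum{\rm vol}({\rm Stab}(x_1,\dots,x_\ell))^{-1}\prod_{i\bmod\ell}f(x_i^{-1}x_{i+1}),\]
summed over the $G$-orbits in $(G/K)^\ell$. The inverse volumes are integers, and the terms are invariant under cyclic shift. If an orbit is fixed by the shift, some $g$ satisfies $gx_i=x_{i+1}$ for all $i$. Then $g$ lies in the compact stabilizer of the set $\{x_i\}$, and permutes this set with order dividing $\ell$, hence trivially. So only the diagonal orbit survives modulo $\ell$.

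(b) If $y\notin\Q$, some homomorphism $A\to\bar\Q$ sends $y$ to an irrational number $y'$; for transcendental $y$ this follows from Chevalley's constructibility theorem. The image of $A$ lies in the $S$-integers of a Galois number field. The congruences show that almost all Frobenius elements fix $y'$, contradicting Chebotarev's theorem.
\end{proof}

\begin{lem}\label{rat}
The numbers $q_0$ and $q_1$ are rational.
\end{lem}
\begin{proof}
Put $m(X)=(Z^2-4)/((Z-a)(Z+b))$, so that $m(0)=1$. Its poles in the unit disc are $z_+=q_\alpha^{-1}$ and, if $q_{\alpha*}>1$, $z_-=-q_{\alpha*}^{-1}$. The residues of $-m\,dX/X$ at these points are
\[r_+=\frac{q_\alpha-q_\alpha^{-1}}{a+b},\qquad r_-=\frac{q_{\alpha*}-q_{\alpha*}^{-1}}{a+b}.\]
If $q_{\alpha*}=1$ then $r_-=0$, and we omit $z_-$ from the sums below. Since $a+b=(q_0^{1/2}+q_0^{-1/2})(q_1^{1/2}+q_1^{-1/2})$,
\begin{equation}\label{r}
r_++r_-=\frac{q_1-1}{q_1+1},\qquad r_+-r_-=\frac{q_0-1}{q_0+1}.
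\end{equation}

Choose $K$ with $I(x)^K\neq0$. The functions $1$ and $X^k+X^{-k}$ on $D/W$, extended by zero to the other components, belong to the Bernstein centre. Apply them to the characteristic function of $K$, obtaining $\phi$ and $\phi_k$ for $k\ge1$.

We use the Plancherel formula \cite{Wa}. Its continuous part has density proportional to $m$ on $D_\un$, and $\dim I(x)^K$ is constant. By Casselman's criterion and (P1), the square-integrable representations lie over the zeros of $j$. Taking residues, we find real numbers $n_\pm$ and $d>0$ with
\begin{align*}
\phi(1)&=d(1-r_+-r_-)+\textstyle\sum_\pm n_\pm,\\
\phi_k(1)&=\textstyle\sum_\pm\big((n_\pm-2dr_\pm)z_\pm^k+n_\pm z_\pm^{-k}\big).
\end{align*}
Write the last sum as $\sum_zc_zz^k$, over the distinct poles $z$ of $m$.

Let $A$ be generated by the values of $\phi$ and $\phi_1$, the numbers $c_z$ and $z^{\pm1}$, and the inverses of the differences of the poles. Each $\phi_k$ is an integral polynomial in $\phi_1$, with $\phi$ as unit, and $\phi_k^{*\ell}\equiv\phi_{k\ell}$ modulo $\ell$. By Lemma \ref{zal}(a), for almost all $\ell$,
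\[\textstyle\sum_z(c_z-c_z^\ell)z^{k\ell}\equiv0\bmod\ell A\qquad(k\ge1).\]
The Vandermonde determinant of this system is a unit modulo $\ell$, so $c_z^\ell\equiv c_z$. As $\phi$ is idempotent, also $\phi(1)^\ell\equiv\phi(1)$. By Lemma \ref{zal}(b), $\phi(1)$ and the $c_z$ are rational. Hence $n_\pm$ and $dr_\pm$ are rational, then $d$, and then $r_\pm$. Now apply (\ref{r}).
\end{proof}

For each prime $\ell\ne p$, fix an isomorphism $\C\cong\bar\Q_\ell$. A representation is \emph{integral} if it has an admissible stable $\bar\Z_\ell$-lattice. An irreducible supercuspidal representation is integral if and only if its central character is \cite[II.4.12]{Vi}. An irreducible representation is integral if and only if its supercuspidal support is \cite[Corollary 1.6]{DHKM}. The next argument uses the $\ell$-adic analogue of Casselman's criterion, due to Dat \cite{Da}.

\begin{lem}\label{unit}
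The numbers $q_0$ and $q_1$ are integral powers of $p$.
\end{lem}
\begin{proof}
By Lemma \ref{rat} it suffices to show that $X(x)$ is an $\ell$-adic unit, for each zero $x$ of $j$ and each $\ell\ne p$. Twisting by $\Psi(G)$, we may assume that the central character $\omega_x$ has finite order on $A_G$. Choose $a_1\in A_M$ strictly contracting $U$, and put $a_0=a_1s(a_1)^{-1}$. Then $\Psi(G)$ kills $a_0$, and $\omega_y(a_0)=1$ when $sy=y$. So there is an integer $e\ne0$ with $\omega_y(a_0)=X(y)^e$ for all $y\in D$.

Suppose that $X(x)$ is not a unit. Then $x$ is not integral. The reducible representation $I(x)$ has two constituents, whose normalized Jacquet modules along $P$ are $x$ and $sx$. Since $X(sx)=X(x)^{-1}$, there is a constituent $\rho$ on whose Jacquet module $a_0$ acts by an $\ell$-adic integer. We show that $\rho$ is integral, contradicting \cite{DHKM}.

Take $P$ standard. We use Bernstein's decomposition of the Hecke algebra \cite{Be}. For arbitrarily small pro-$p$ groups $K$, with idempotent $e_K$, every $e_Kge_K$ is a product $f\,(e_Kte_K)\,f'$. Here $f,f'$ run through a finite set, and $t$ runs through a finitely generated monoid in a maximal split torus, on which $t\mapsto e_Kte_K$ is multiplicative. The nonzero eigenvalues of $e_Kte_K$ on $\rho^K$ are eigenvalues of $t$ on the Jacquet module along the standard parabolic subgroup contracted by $t$.

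That module vanishes unless the subgroup is $G$ or $P$, because $\bar P$ is conjugate to $P$. In these two cases a positive power of $t$ lies in $a_0^iA_G$ with $i\geq0$, up to a compact element of $A_M$. So all the eigenvalues are integral, and the operators $\rho(e_Kge_K)$ form an $\ell$-adically bounded set. Now $\rho$ is defined over a finite extension of $\Q_\ell$, and the $G$-translates of a nonzero vector span an admissible lattice.
\end{proof}

The last step is Smith theory, in the manner of Treumann and Venkatesh \cite{TV}, applied to intertwining integrals.

\begin{lem}\label{smith}
Let a cyclic group $C$ of order $\ell^n>1$, $\ell\ne p$, act by automorphisms on a pro-$p$ group $\cU$. Let $C_1\subset C$ have order $\ell$, and let $\cU_0$ be a $C$-stable open subgroup. Give $\cU_0$ and $\cU_0^{C_1}$ volume $1$. If $f$ is a locally constant $C$-invariant function from $\cU$ to a $\Z_\ell$-module $L$, then
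\[\int_\cU f\equiv\int_{\cU^{C_1}}f\mod\ell^nL.\]
\end{lem}
\begin{proof}
Choose a $C$-stable open subgroup $\cU_1\subset\cU_0$ under which $f$ is right invariant. A $C_1$-stable coset of $\cU_1$ is an inverse limit of $C_1$-sets of $p$-power cardinality, so it contains a fixed point. Hence $(\cU/\cU_1)^{C_1}=\cU^{C_1}/\cU_1^{C_1}$. The remaining cosets fall into free $C$-orbits. So the sums of $f$ over $\cU/\cU_1$ and $\cU^{C_1}/\cU_1^{C_1}$ are congruent. For the same reason the $\ell$-adic units $[\cU_0:\cU_1]$ and $[\cU_0^{C_1}:\cU_1^{C_1}]$ are congruent.
\end{proof}

Let $B=\C[M/M^1]$ be the ring of regular functions on $\Psi(M)$. The Gauss norm $\|\sum c_\nu\nu\|=\max|c_\nu|_\ell$ is multiplicative, so it extends to the fraction field. Let $j^G_\sigma$ be the rational function
\[\psi\mapsto J_{P|\bar P}(\sigma\otimes\psi)\,J_{\bar P|P}(\sigma\otimes\psi),\]
for Haar measures giving the compact open subgroups of $U$ and $\bar U$ volumes in $p^\Z$.

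\begin{lem}\label{cong}
Let $G$ be any connected reductive $F$-group, and let $M$ be $G$ or a maximal Levi subgroup. Let $\ell^n>1$ divide $q-1$, and let $(\sigma,E)$ be an integral irreducible supercuspidal representation of $M$. Then $\|j^G_\sigma-p^e\|\le|\ell^n|_\ell$ for some $e\in\Z$.
\end{lem}
\begin{proof}
We use induction on $\dim G$. If $G=M$ then $j^G_\sigma=1$. Otherwise the image of $A_M$ in the adjoint group is a split torus of dimension one. Its $F$-points contain a cyclic group $C$ of order $\ell^n$, which acts faithfully on $G$ and trivially on $M$. Let $H$ be the identity component of the algebraic group $G^{C_1}$. It is reductive, it has smaller dimension than $G$, and $M$ is $H$ or a maximal Levi subgroup of $H$. The corresponding unipotent radicals are $U^{C_1}$ and $\bar U^{C_1}$.

A polynomial section of the family induced from $\sigma\otimes\psi$ is a function $f=\sum_\nu f_\nu\,\nu\colon G\to E\otimes B$. The Iwasawa projection $\bar U\to M/M^1$ is proper. So, for each $\nu$, the function $\bar u\mapsto f_\nu(\bar ug)$ has compact support, uniformly for $g$ in a compact set. By \cite[IV.1]{Wa} the intertwining integrals converge absolutely when $|\psi|$ lies in a suitable open set, and there is a nonzero $N\in B$ such that $NJ_{\bar P|P}$ and $NJ_{P|\bar P}$ take polynomial sections to polynomial sections. Comparing Laurent coefficients in the domain of convergence gives
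\[(NJ_{\bar P|P}f)_\nu(g)=\int_{\bar U}(Nf)_\nu(\bar ug)\,d\bar u.\]
The same holds with $P$ and $\bar P$ exchanged, and therefore
\begin{equation}\label{double}
\big(N^2j^G_\sigma\,f(1)\big)_\nu=\int_U\Big(\int_{\bar U}(N^2f)_\nu(\bar uu)\,d\bar u\Big)du.
\end{equation}
The inner integral is a compactly supported function of $u$.

The restriction $f|_H$ is a polynomial section for $H$ and the integral representation $\sigma'=\sigma\otimes(\delta_P/\delta_{P\cap H})^{1/2}$. Choose $N$ so that (\ref{double}) holds for $(H,\sigma')$ as well, and scale it so that $\|N\|=1$.

Let $L\subset E$ be an $M$-stable lattice and $\xi$ a member of a basis of $L$. Let $\bar U_0\subset\bar U$ and $U_0\subset U$ be $C$-stable compact open subgroups. Give volume $1$ to them and to their groups of $C_1$-fixed points. Take for $f$ the section supported on $P\bar U_0$ and equal to $\xi$ on $\bar U_0$. Then each $(N^2f)_\nu$ is $C$-invariant, with values in $L$.

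Fix $\nu$. In (\ref{double}), for $G$ and $H$ at once, we may replace first $U$ and then $\bar U$ by large $C$-stable compact open subgroups. Lemma \ref{smith}, applied to their product, shows that the two right-hand sides are congruent modulo $\ell^nL$. This holds for all $\nu$, so
\[\|j^G_\sigma-j^H_{\sigma'}\|=\|N^2j^G_\sigma-N^2j^H_{\sigma'}\|\le|\ell^n|_\ell.\]
The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{par}]
Choose $\sigma\in D$ with $X(\sigma)=1$ and with $\omega_\sigma$ of finite order on $A_G$. Since $s$ fixes $\sigma$, the character $\omega_\sigma$ has finite order, and $\sigma$ is integral for every $\ell\neq p$. With this base point, $X$ is a nontrivial element of $M/M^1$.

Let $\ell^n$ divide $q-1$. By (\ref{j}) and Lemma \ref{cong},
\[c(Z-a)(Z+b)\equiv p^e(Z^2-4)\mod\ell^n\bar\Z_\ell[Z].\]
So $c$ is a unit, and $a-b\equiv ab-4\equiv0$. Put $d_i=(q_i-1)^2/q_i$. Direct calculation gives
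\[d_0+d_1=ab-4,\qquad d_0d_1=(a-b)^2.\]
Thus the $d_i/\ell^n$ are the roots of a monic polynomial over $\bar\Z_\ell$. As $\ell^n$ was arbitrary, $q-1$ divides $(q_i-1)^2$.

By Lemma \ref{unit}, $q_i=p^g$ with $g\ge0$. Write $q=p^f$ and $r=p^{\gcd(f,g)}$. Then $\gcd(q-1,q_i-1)=r-1$, so $q-1$ divides $(r-1)^2$. But $q$ is a power of $r$ and $(r-1)^2<r^2-1$. Hence $q=r$, that is, $f$ divides $g$.
\end{proof}

\section{Graded Hecke algebras}

Let $R$ be a reduced root system, with a base, in the dual of a real vector space $\fa$. Let $\fa_R$ be the span of the coroots, and $k\colon R\to\R_{>0}$ a $W(R)$-invariant function. The algebra $\HH(R,k)$ is generated by $W(R)$ and the ring $S$ of complex polynomials on $\fa$, with $\xi s_\alpha-s_\alpha\,s_\alpha(\xi)=k_\alpha\xi(\alpha^\vee)$ for $\alpha$ simple and $\xi$ linear. Let $\Irr_0(R)$ be the set of its irreducible tempered modules with weights in $\fa$. Their weights lie in $\fa_R$, and the set does not depend on $\fa$. For $y\in\fa$ put
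\[R_y=\{\alpha:\alpha(y)=0\},\qquad i_R(y)=\#\{\alpha:\alpha(y)=k_\alpha\}-\#R_y.\]
A point $v\in\fa_R$ is \emph{residual} if $i_R(v)={\rm rank}\,R$. We use the following facts.

\medskip
\noindent\textbf{(H1)} \cite{Ev} The irreducible modules with weights in $\fa$ correspond bijectively to the pairs $(y,\tau)$ with $y\in\fa$ dominant and $\tau\in\Irr_0(R_y)$. One shifts the weights of $\tau$ by $y$, induces, and takes the unique irreducible quotient. It is tempered if and only if $y=0$.

\noindent\textbf{(H2)} \cite[Theorem 6.5]{So1} Let $\delta$ be a diagram automorphism preserving $k$. The characters of the irreducible $\HH(R,k)\rtimes\langle\delta\rangle$-modules lying over $\Irr_0(R)$ restrict to a basis of the class functions on $W(R)\rtimes\langle\delta\rangle$.

\noindent\textbf{(H3)} \cite{Op,So6} For dominant $y$, a module induced from $\Irr_0(R_y)$ has its composition factors in $\Irr_0(R)$. The central character of each member of $\Irr_0(R)$ contains a residual point of a parabolic subsystem.

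\noindent\textbf{(H4)} \cite[\S3]{HO}, \cite[Appendix A]{Op} One always has $i_R(v)\le{\rm rank}\,R$. If $v$ is residual, then $-v\in W(R)v$.

\begin{lem}\label{lat}
The weights of any $\tau\in\Irr_0(R)$ lie in the additive group $L$ generated by the vectors $\frac12k_\alpha\alpha^\vee$.
\end{lem}
\begin{proof}
By (H3) it is enough to treat a residual point $v$. Let $R'$ be the smallest reflection-closed subset of $R$ containing the roots with $\alpha(v)\in\{0,\pm k_\alpha\}$. Then $i_{R'}(v)=i_R(v)$. By (H4), $R'$ has full rank and $-v\in W(R')v$. The generating reflections move $v$ by $0$ or $\pm k_\alpha\alpha^\vee$, so $W(R')$ fixes $v$ modulo $2L$. Hence $2v\in2L$.
\end{proof}

We now attach a central character to every automorphism of $(R,k)$. Decompositions by elliptic classes of this kind appear in \cite{CH} and \cite[Theorem E]{So4}. We need one that commutes with all isomorphisms.

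Let $Q$ be a coset of $W(R)$ in ${\rm Aut}(R,k)$, and let $\delta\in Q$ preserve the base. Write $\Cl(Q)$ for the functions on $Q$ invariant under conjugation by $W(R)$. For $w\in Q$, let $R_w$ be the set of roots vanishing on $\fa_R^w$, and $Q_w$ the coset $W(R_w)w$. Call $w$ \emph{elliptic} if $\fa_R^w=0$. Every $w$ is elliptic as an automorphism of $R_w$.

A $\delta$-stable $\tau\in\Irr_0(R)$ extends to $\HH(R,k)\rtimes\langle\delta\rangle$. The character of the extension on $Q$ is defined up to a scalar, and by (H2) and Clifford theory these functions form a basis of $\Cl(Q)$. We grade $\Cl(Q)$ by the set $\fa_R/W(R)$, taking as the \emph{degree} of each basis element the central character of $\tau$. The grading is compatible with isomorphisms and with products.

Induction $\Cl(Q_w)\to\Cl(Q)$ sends degree $o$ to degree $W(R)o$. Indeed, after conjugation a generic $y\in\fa_R^w$ is dominant. Then $\delta y=y$, $R_w=R_y$ and $Q_w=W(R_y)\delta$, and (H3) applies.

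\begin{lem}\label{ell}
Suppose that $Q$ permutes the components of $R$ transitively. An automorphism $g$ of $R$ that normalizes $Q$ fixes each elliptic $W(R)$-class in $Q$.
\end{lem}
\begin{proof}
Let $w\in Q$ be elliptic, and let $R_1$ be one of the $m$ components. The class of $w$ is determined by the $W(R_1)$-class of the elliptic element $w^m|_{R_1}$. Multiplying $g$ on the right by a power of $w$, we may assume $gR_1=R_1$. So we may take $R$ irreducible.

The group ${\rm Aut}(R)/W(R)$ is then trivial, $S_2$ or $S_3$. If $w\notin W(R)$, its image generates its own centralizer, so $g\in W(R)\langle w\rangle$ and we are done. If $w\in W(R)$, the claim is clear for $g\in\pm W(R)$, which leaves type $D_n$. There an elliptic class is determined by the lengths $n_i$ of its negative cycles, hence by its characteristic polynomial $\prod(x^{n_i}+1)$.
\end{proof}

\begin{lem}\label{theta}
To all triples $(R,k,w)$ one can attach, compatibly with isomorphisms, a $W(R_w)$-orbit $\bh(w)\subset\fa_{R_w}$ and a function $\theta_w\in\Cl(W(R)w)$ such that:

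(a) $\bh(w)$ depends only on $(R_w,k|_{R_w},w|_{R_w})$, and is the central character of a member of $\Irr_0(R_w)$;

(b) $\theta_w$ is homogeneous of degree $W(R)\bh(w)$;

(c) as $w$ runs over the $W(R)$-classes in a coset $Q$, the $\theta_w$ form a basis of $\Cl(Q)$.
\end{lem}
\begin{proof}
Suppose first that $Q$ is transitive on the components. The functions vanishing on the elliptic set are spanned by those induced from the $Q_w$ with $w$ not elliptic, so they form a graded subspace. Choose a homogeneous basis of the quotient, and index it in any way by the elliptic classes. By Lemma \ref{ell} the finite group ${\rm Aut}(R,k,Q)$ fixes these basis elements, and hence their degrees. Lift them to homogeneous elements of $\Cl(Q)$ and average over this group. This defines $\theta_w$ for elliptic $w$, and we let $\bh(w)$ be its degree. We make the choice once for each isomorphism class of $(R,k,Q)$. By invariance it transports unambiguously to all isomorphic triples.

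For a general elliptic $w$, take the tensor product over the orbits of $w$ on the components. For arbitrary $w$, define $\bh(w)$ by means of $R_w$, and induce the function attached to $(R_w,k,w)$ from $Q_w$ to $Q$. This gives (a) and (b).

For (c) it suffices to show that the $\theta_w$ span. The elements $w'\in Q_w$ that are elliptic for $R_w$ have the same fixed space as $w$, and the other elements of $Q_w$ have larger fixed spaces. So some combination of these $\theta_{w'}$ is the characteristic function of the class of $w$, plus a function supported on elements with fixed space of larger dimension. Descending induction on $\dim\fa_R^w$ finishes the proof.
\end{proof}

Let a finite group $\Gamma$ act linearly on $\fa$, preserving $R$, its base and $k$. Let $\natural$ be a $2$-cocycle of $\Gamma$. Put $W'=W(R)\rtimes\Gamma$ and $\HH=\HH(R,k)\rtimes\C[\Gamma,\natural]$.

\begin{lem}\label{count}
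The irreducible $\HH$-modules with weights in $\fa$ are in bijection with the $W'$-orbits of pairs $(w,y)$, where $y\in\fa$ and $w$ is regular in $W'_y$. The module attached to $(w,y)$ has central character $W'(y+\bh(w))$. It is tempered if and only if $y=0$.
\end{lem}
\begin{proof}
We first count the tempered modules whose central character is a given $W'$-orbit $o$. Let $A=\prod\End(\tau)$, over the $\tau\in\Irr_0(R)$ with weights in $o$. The modules in question are the simple modules of the semisimple algebra $A\rtimes\C[\Gamma,\natural]=\bigoplus_\gamma AT_\gamma$. Their number is the dimension of its space of traces.

A trace is a family of linear forms on the spaces $AT_\gamma$ that vanishes on commutators with $A$ and is invariant under conjugation by each $T_g$. For fixed $\gamma$, the forms vanishing on commutators with $A$ have as a basis the twisted characters of the $\gamma$-stable $\tau$. Restriction to $W(R)T_\gamma$ therefore identifies them with the span of the $\theta_w$ with $w\in W(R)\gamma$ and $\bh(w)\subset o$.

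Conjugation by $T_g$ acts on this span as transport of structure, multiplied by a scalar depending only on $g$ and $\gamma$. So it commutes with the linear map sending each $\theta_w$ to the characteristic function of the $W(R)$-class of $w$. Our space of traces is thus isomorphic to the space of traces on $\C[W',\natural]$ supported on $\{w:\bh(w)\subset o\}$. Its dimension is the number of regular classes in that set. This gives the bijection for $y=0$.

The correspondence (H1) is $\Gamma$-equivariant, and intertwining operators for $\tau$ induce intertwining operators for the Langlands quotient. So $(y,\tau)$ and its Langlands quotient have the same stabilizer in $\Gamma$ and the same Clifford cocycle. Hence the irreducible $\HH$-modules lying over a dominant $y$ correspond to the irreducible $\HH(R_y,k)\rtimes\C[\Gamma_y,\natural]$-modules lying over $\Irr_0(R_y)$, with central characters shifted by $y$. Apply the first part to this algebra. Its group is $W'_y$, and $\bh(w)$ is unchanged because $R_w\subset R_y$.
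\end{proof}

\begin{lem}\label{red}
Let $v\in\fa$. The module ${\rm Ind}_S^\HH\C_v$ is reducible if and only if $y+\bh(w)\subset W'v$ for some $w\in W'-\{1\}$ and $y\in\fa^w$. If $\natural$ is trivial, it then has two inequivalent constituents.
\end{lem}
\begin{proof}
By Clifford theory the module is irreducible if and only if ${\rm Ind}_S^{\HH(R,k)}\C_v$ is irreducible and its class has trivial stabilizer in $\Gamma$. This condition does not involve $\natural$, so we may take $\natural=1$.

The module now restricts to the regular representation of $W'$, which contains the trivial representation once. So if it is reducible, it has two inequivalent constituents. If it is irreducible, it is a quotient of every ${\rm Ind}_S^\HH\C_{wv}$, and so is isomorphic to all of them. It is then the only irreducible module with central character $W'v$. Thus reducibility means that Lemma \ref{count} gives at least two orbits of pairs over $W'v$. Exactly one orbit has $w=1$.
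\end{proof}

\section{The general reductive group}

\begin{proof}[Proof of Theorem \ref{main}]
We first check that $\frac12k_\alpha\alpha^\vee\in X_*(T)$ for $\alpha\in R_u$. If $q_{\alpha*}=1$, then $k_\alpha\in2\Z$ by Theorem \ref{par}. If $q_{\alpha*}>1$, that theorem gives $k_\alpha\in\Z$. In this case $s_\alpha$ fixes all points with $X_\alpha=\pm1$, hence every $\psi\in T$ with $\alpha(\psi)=-1$. So $\alpha^\vee(-1)=1$, that is, $\alpha^\vee\in2X_*(T)$.

(1) Let $Y$ be a component of $D^w$ and choose $u\in Y\cap D_\un$. Let $\bh(w,Y)$ be the orbit that Lemma \ref{theta} attaches to $(R_u,k,w)$. If $\alpha$ vanishes on $\fa^w$, then $X_\alpha$ is constant on $Y$. So $(R_u)_w$, its parameters and $\bh(w,Y)$ are independent of $u$, and $W((R_u)_w)$ fixes $Y$ pointwise. By Lemma \ref{lat}, $\bh(w,Y)\subset X_*(T)$. Choose $h_{w,Y}$ in this orbit. For $w=1$ the system $(R_u)_w$ is empty and $h_{w,Y}$ is trivial.

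For $x\in Y$, the point $Wh_{w,Y}(t)x$ does not depend on the choice of $h_{w,Y}$. Moreover $\bh(gwg^{-1},gY)=g\,\bh(w,Y)$ for $g\in W$. Hence the maps
\[Y\times\C^\times\to D/W\times\C^\times,\qquad(x,t)\mapsto(Wh_{w,Y}(t)x,\,t)\]
descend to a morphism $\Pi$ on $D\q W\times\C^\times$. Each of them is a closed immersion followed by a finite quotient map, so $\Pi$ is finite.

(2) Partition both sides by the orbit $Wu$ of the unitary part. The points of $(D\q W)_\natural$ over $Wu$ are the $[w,y\cdot u]$, with $(w,y)$ as in Lemma \ref{count} for $\HH_u$. The set $\fa^w\cdot u$ lies in a single component of $D^w$, so
\[\pi_{\sqrt q}[w,y\cdot u]=W\big((y+\bh(w))\cdot u\big).\]
Now combine Lemma \ref{count} with (P2).

(3) Let $\fX$ be the image of $(D\q W-D/W)\times\C^\times$ under $\Pi$, as a reduced closed subscheme. Its coordinate ring embeds in $\cO(D\q W-D/W)[t^{\pm1}]$. It is therefore torsion-free, hence flat, over $\C[t^{\pm1}]$. The fibre at $t$ has underlying variety $\fX_t$. We have $\fX_1=(D/W)_\rho$ by definition, and $\fX_{\sqrt q}=(D/W)_\red$ by (P2) and Lemma \ref{red}.
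\end{proof}

In the counterexamples we must allow arbitrary cocharacters.

\begin{defn}
A bijection $\mu\colon D\q W\to\Irr(G)^\fs$ is \emph{geometric} if $(\infch)\circ\mu=\pi_{\sqrt q}$, where $\pi_t$ is given by the formula in Theorem \ref{main}(1) for some cocharacters $h_{w,Y}$, trivial for $w=1$.
\end{defn}

Among the assertions of the conjecture in \cite{ABP} is the existence of a continuous geometric bijection.

\begin{lem}\label{rigid}
Let $\mu$ be geometric, and let $u\in D_\un$ have $R_u=\emptyset$. Let $w\in W_u-\{1\}$ be such that $\fa^w\not\subset\fa^{w'}$ for all $w'\in W_u-\{1,w\}$. Then there is $h\in\fa^w$ such that, for all $y\in\fa^w$, the representation
\[\nu_w(y)=\mu[w,(y-h)\cdot u]\]
has infinitesimal character $W(y\cdot u)$.
\end{lem}
\begin{proof}
Let $h=h_{w,Y}$, where $u\in Y$. We need only show that $h\in\fa^w$. Over each point of $(\fa^w+h)\cdot u$ lie at least two irreducible representations, one coming from $w$ and one from $1$. Since $R_u=\emptyset$, Lemma \ref{count} shows that such a point has nontrivial isotropy group. So the affine space $\fa^w+h$ is covered by the $\fa^{w'}$ with $w'\ne1$, and lies in one of them. The hypothesis forces $w'=w$.
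\end{proof}

We also put $\nu_1(y)=\mu[1,y\cdot u]$.

\section{The special linear group $\SL(16)$}

We give $\Irr(G)^\fs$ the Jacobson topology, and $D\q W$ either the Zariski or the analytic topology.

\begin{thm}\label{cont}
For every $F$ there is a split group with a principal series component admitting no continuous geometric bijection. If $p=2$, and $F$ has characteristic $2$ or degree at least $3$ over $\Q_2$, the group can be taken to be $\SL(16)$.
\end{thm}
\begin{proof}
We first find a unitary character $u$ of a split maximal torus such that
\begin{quote}
$(*)$ $W\cong(\Z/2\Z)^4$ fixes $u$, every nontrivial character of $W$ occurs in $\fa$, and $u$ is ramified on every coroot of $G$.
\end{quote}
Under the hypothesis for $\SL(16)$, there is a group $A$ of $16$ characters of $F^\times/F^{\times2}$ with distinct restrictions to the units. Take for $u$ the restriction of $\bigotimes_{\eta\in A}\eta$. Then $W=A$, acting by translations, and $\fa=\R^A/\R$.

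For arbitrary $F$, put $I=\F_2^4-\{0\}$ and
\[G=\Big\{(g_i)\in\GL(2)^I:\prod_{i\,:\,i_n=1}\det g_i=1\ \text{ for }n=1,\dots,4\Big\}.\]
The equations express four of the determinants in terms of the others, so $G$ is connected and split. Let $\eta$ be a ramified quadratic character, and let $u$ send $({\rm diag}(a_i,d_i))_i$ to $\prod\eta(a_i)$. An element $(w_i)$ of the Weyl group $\F_2^I$ multiplies $u$ by $\prod\eta(\det g_i)^{w_i}$. This character is trivial if $i\mapsto w_i$ is linear, and is ramified otherwise. So $(*)$ holds.

By $(*)$ all the $j_\alpha$ are constant. By \cite[Theorem F]{So3}, the endomorphism algebra of Bernstein's progenerator is $\bigoplus_w\cO(D)J_w$, where $J_w$ acts on $\cO(D)$ through $w$ and $J_wJ_{w'}\in\cO(D)^\times J_{ww'}$. By Rodier's theorem, the Whittaker coinvariants of the progenerator are free of rank one over $\cO(D)$. Rescale each $J_w$ by a unit so that it fixes a chosen generator. The algebra is then $\cO(D)\rtimes W$.

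Its simple modules over $y\cdot u$ correspond to the characters $\xi$ of $W_y$, and restrict to $W$ as ${\rm Ind}_{W_y}^W\xi$. The simple modules containing a given character $\varphi$ of $W$ form an open set, since they are those on which an idempotent does not vanish. This set contains exactly one module over $y\cdot u$, the one with $\xi=\varphi|_{W_y}$.

Suppose that $\mu$ is geometric and continuous. By $(*)$, Lemma \ref{rigid} applies to every $w\ne1$. Let $\varphi_w$ be the character of $W$ corresponding to $\nu_w(0)$. By continuity, $\nu_w(y)$ corresponds to $\varphi_w|_{W_y}$ for small $y\in\fa^w$. By $(*)$, every subgroup $J\subset W$ equals $W_y$ for arbitrarily small $y$. As $\mu$ is injective, the characters $\varphi_w|_J$, $w\in J$, are distinct.

Write $W$ additively, and regard $f_w=\varphi_w-\varphi_0$ as a linear form $W\to\F_2$. Subgroups of order $2$ give $f_w(w)=1$ for $w\ne0$. Let $w,w'$ be distinct and nonzero. On the basis $(w,w')$ of the subgroup they generate,
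\[f_w=(1,f_w(w')),\qquad f_{w'}=(f_{w'}(w),1),\qquad f_{w+w'}=(1,0)\text{ or }(0,1).\]
These three forms are distinct, so $f_w(w')+f_{w'}(w)=1$.

Let $E$ be the $15\times15$ matrix $(f_w(w'))_{w,w'\neq0}$ over $\F_2$. It has rank at most $4$, so $E+E^t$ has rank at most $8$. But $E+E^t$ is the sum of the identity and the all-ones matrix, so its rank is at least $14$. This is a contradiction.
\end{proof}

The argument uses only the algebra $\cO(D)\rtimes W$. So the continuity asserted in \cite[\S5.4]{So2} also fails for some extended affine Hecke algebras. We have made no use of that assertion.

\section{The spin group $\Spin(11)$}

Assume that $q\equiv3\bmod4$. Our example follows the pattern of \cite[Example 5.5]{ABPS3}, but places the quaternion algebra inside the inducing datum of a supercuspidal representation of a split group. For related phenomena in quasi-split groups, see \cite{AP} on multiplicities and \cite{AFO} on Hecke algebras of types.

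Let $\sn$ be the spinor norm, with values in $F^\times/F^{\times2}\cong(\Z/2\Z)^2$. The letter $\omega$ will denote a character of this group.

\begin{lem}\label{tau}
The split group $\SO(7)$ has an irreducible supercuspidal representation $\tau$ with invertible operators $T_\omega$ such that $T_\omega\tau(g)=\omega(\sn\,g)\tau(g)T_\omega$ for all $\omega$ and $g$. For distinct nontrivial $\omega,\omega'$, the operators $T_\omega$ and $T_{\omega'}$ anticommute.
\end{lem}
\begin{proof}
Let $\DD$ be the quaternion division algebra, with reduced norm $N$ and trace zero part $\DD_0$. The quadratic space $(\DD_0,N)\perp(\DD,-N)$ is split of dimension $7$. Let $\varpi$ be a uniformizer of $F$. Choose $a,b\in\DD_0$ with $a^2=\varpi^{-1}$ and $b^2=-\varpi^{-1}$. Let $X\in\mathfrak{so}(7)$ vanish on $\DD_0$ and act on $\DD$ by $v\mapsto av-vb$.

The nonzero eigenvalues of $X$ are $(\pm1\pm\sqrt{-1})\varpi^{-1/2}$. So its connected centralizer is the anisotropic tame twisted Levi subgroup $G^0=\SO(\DD_0)\times S$, with $S$ a maximal torus of $\SO(\DD)$. Every root outside $G^0$ takes a value of valuation $-1/2$ on $X$. Since $p$ is odd, a character $\phi$ of $S$ of depth $1/2$ represented by $X$ gives a generic character of $G^0$ in the sense of Yu.

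The group $S$ consists of the maps $v\mapsto xvy^{-1}$ with $x\in F(a)^\times$, $y\in F(b)^\times$ and $Nx=Ny$. The spinor norm of such a map is $Nx$. This is a norm from two different quadratic extensions, hence a square. So $\sn$ is trivial on $S$.

On $\SO(\DD_0)=\DD^\times/F^\times$ the spinor norm is $N$, and is onto. The tame quotient of this group is dihedral of order $2(q+1)$. It has a dihedral quotient of order $8$, whose centre is the image of $\ker\sn$. Let $\rho$ be the irreducible representation of dimension $2$ of the latter quotient, inflated to $G^0$.

Yu's construction \cite{Yu,Fi} attaches to $(G^0\subset\SO(7),\rho,\phi)$ an irreducible supercuspidal representation $\tau={\rm ind}_K^{\SO(7)}(\rho\otimes\lambda)$. Here $K=G^0K_+$ with $K_+$ a normal pro-$p$ subgroup, $\rho$ is extended trivially to $K_+$, and $\lambda$ is a representation of $K$ built from $\phi$. Put $\Omega=\ker\sn$. Then $K\Omega=\SO(7)$, and $\rho$ is scalar on $K\cap\Omega$. So $\tau|_\Omega$ is a sum of two isomorphic representations.

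By Clifford theory, $\End_\Omega(\tau)$ is the sum of the four spaces of intertwiners from $\tau$ to its twists by $\omega\circ\sn$, each of dimension at most one. It contains $M_2(\C)$. Hence all four spaces are nonzero, and they form a noncommutative twisted group algebra of $(\Z/2\Z)^2$.
\end{proof}

\begin{thm}\label{spin}
Let $G$ be the split group $\Spin(11)$, with $q\equiv3\bmod4$. There is a component $\fs$ such that:

(a) $I(u)\cong\rho\oplus\rho$, with $\rho$ irreducible, for some $u\in D_\un$, and $\natural_u$ is not a coboundary;

(b) there is no geometric bijection $D\q W\to\Irr(G)^\fs$, continuous or not;

(c) the $\Z/2\Z$-graded spaces $\HP_*(\mathcal H(G)^\fs)$ and ${\rm H}^*(D\q W;\C)$ are not isomorphic.
\end{thm}
\begin{proof}
(a) The image of $G$ in $\SO(11)$ is $\ker\sn$. Let $M$ be the inverse image of the Levi subgroup $\GL(1)^2\times\SO(7)$, on which $\sn(a_1,a_2,g)=a_1a_2\,\sn(g)$. Let $\sigma(\chi_1,\chi_2)$ be the pullback of $\chi_1\otimes\chi_2\otimes\tau$ to $M$. It is irreducible, because $M$ maps onto $\SO(7)$. By Lemma \ref{tau} and Clifford theory, it determines $(\chi_1,\chi_2)$ exactly up to multiplication by a pair $(\omega,\omega)$.

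Let $\chi$ be unramified of order $4$, put $\epsilon=\chi^2$, and let $\eta$ be ramified quadratic. Take $u=\sigma(\chi,\chi\eta)$ and $\fs=[M,u]_G$. The group $N_G(M)/M$, of type $B_2$, permutes and inverts the $\chi_i$. One finds $W_u=\{1,s,s',ss'\}$, where
\[s(\chi_1,\chi_2)=(\chi_2,\chi_1),\qquad s'(\chi_1,\chi_2)=(\chi_2^{-1},\chi_1^{-1}).\]
These two reflections multiply $(\chi,\chi\eta)$ by $\eta$ and by $\epsilon\eta$ respectively.

Let $\bar I(\chi_1,\chi_2)$ be the representation of $\SO(11)$ induced from $\chi_1\otimes\chi_2\otimes\tau$. Then $I(u)$ is the pullback of $\bar I(\chi,\chi\eta)$. The latter is irreducible, since its inducing datum is unitary and has trivial stabilizer. So $I(u)$ is semisimple and $\dim\End_G I(u)\le4$.

The formula $(A_\omega f)(g)=\omega(\sn\,g)T_\omega f(g)$ defines $G$-isomorphisms
\[A_\omega\colon\bar I(\chi_1,\chi_2)\to\bar I(\chi_1\omega,\chi_2\omega).\]
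Represent $s$ and $s'$ in the two factors of $\Spin(4)=\SL(2)\times\SL(2)$, acting on the two hyperbolic planes. These representatives commute, centralize $\SO(7)$ and have trivial spinor norm. So the standard intertwining operators $J_s$ and $J_{s'}$ commute with the $A_\omega$. They also commute with each other, because the lengths $1$ and $3$ of $s$ and $s'$ add up to the length of $ss'$. They are defined and invertible on the Weyl orbit of $(\chi,\chi\eta)$, which is free and unitary.

Thus $J_sA_\eta$ and $J_{s'}A_{\epsilon\eta}$ are automorphisms of $I(u)$, and they anticommute by Lemma \ref{tau}. Hence $\End_G I(u)=M_2(\C)$ and $I(u)\cong\rho\oplus\rho$. By Lemma \ref{red}, $\natural_u$ is not a coboundary. So $\Gamma_u$ is not cyclic, and therefore $\Gamma_u=W_u$, $R_u=\emptyset$ and $\kappa(s,s')=-1$.

(b) The spaces $\fa^s$ and $\fa^{s'}$ are distinct lines, and $\fa^{ss'}=0$. Given a geometric bijection, Lemma \ref{rigid} would produce two distinct representations $\nu_1(0)$ and $\nu_s(0)$ over $u$. By (a) there is only one.

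(c) By \cite[Theorem F]{So4},
\[\HP_*(\mathcal H(G)^\fs)\cong\Big(\bigoplus_{w\in\hat W}{\rm H}^*(\hat D^w;\C)\otimes\kappa(w,\cdot)\Big)^{\hat W},\]
with the grading by parity. By the Lefschetz formula, the Euler characteristic of this space is
\[\frac1{|\hat W|}\sum_{ww'=w'w}\kappa(w,w')\,e(\hat D^w\cap\hat D^{w'}),\]
where $e$ is the topological Euler characteristic. The same sum with $\kappa=1$ is $e(D\q W)$. Each intersection is a finite disjoint union of translates of tori, so $e\ge0$ in every term. Lift $s,s'$ to the isotropy group of a point above $u$. For this pair $\kappa=-1$, and the intersection is finite and nonempty. Hence the Euler characteristic of $\HP_*(\mathcal H(G)^\fs)$ is strictly smaller than $e(D\q W)$.
\end{proof}

\end{document}
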